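\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}
\title{A Realizable Intermittency Model For Passive-Scalar Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An intermittency model for a passive scalar is derived from solutions of the advection--diffusion equation. For each joint multifractal spectrum in a broad class obeying the maximum principle and Yaglom's law, a three-dimensional incompressible flow is constructed whose limit of vanishing diffusivity has exactly the prescribed exponents at all orders. This holds for the mixed velocity--scalar structure functions and for the locally averaged scalar dissipation, and the refined similarity relation between the two is proved. A bivariate log-Poisson member of the class combines She--Leveque velocity statistics with scalar exponents that saturate. It replaces the formula of Cao and Chen, which no bounded scalar can obey.
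\end{abstract}
\maketitle

A scalar mixed by turbulence is strongly intermittent, and its inertial range exponents remain a central unknown of turbulence theory \cite{reviews}. Most analytical knowledge concerns Kraichnan's Gaussian, white-in-time velocity \cite{k94}. In real flows the velocity is itself intermittent. Simulations indicate that the scalar exponents $z_q$ level off at high order $q$ \cite{celani}, near $1.2$ in three dimensions \cite{iyer}.

Phenomenological theories postulate a joint cascade for two fields \cite{joint,buaria}, or a hierarchy for the scalar increments \cite{leveque}. Cao and Chen \cite{cc} combined refined similarity with a bivariate version of the log-Poisson model \cite{she,logp} and obtained
\begin{equation}
z_q=3-\frac{q}{36}-2(3/4)^{q/6}-2^{-q/2}
+\gamma_b\,[1-(3/4)^{q/6}]\,[1-2^{-q/2}].
\label{cc}
\end{equation}
As they noted, this fails at high order. It tends to $-\infty$ for every $\gamma_b$, which is impossible for a bounded scalar. More generally, these theories do not show that any advected scalar has the postulated statistics.

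Rigorous work has given inequalities for the exponents \cite{eyink,derosa}, and flows with anomalous scalar dissipation up to the Obukhov--Corrsin regularity \cite{anom}. Hess-Childs and Rowan \cite{hr} constructed a flow with spatial intermittency and showed that the inequalities are sharp in certain parameter ranges. Armstrong and Zahedi \cite{az} computed anomalous exponents for a random flow, to leading order in a small Hurst exponent and for a finite range of orders. Prescribed exponents have been realized for increments treated as abstract random variables \cite{abstract}. We know of no earlier solution of the scalar equation with prescribed nonlinear exponents at all orders.

In this letter, we construct such solutions for a whole class of joint velocity--scalar spectra, and prove refined similarity for them. We then deduce a saturating log-Poisson formula that is exact for one of these flows. The velocity is designed, and is not a Navier--Stokes solution.

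Consider a unit periodic box with a uniform mean scalar gradient,
\begin{equation}
\partial_tT^\kappa+u^\kappa\cdot\nabla T^\kappa=\kappa\nabla^2T^\kappa,
\qquad \nabla\cdot u^\kappa=0,\qquad T^\kappa(x,0)=x_1,
\label{ad}
\end{equation}
where $T^\kappa-x_1$ is periodic. As in a fluid of fixed Schmidt number, the small-scale cutoff of the velocity moves with $\kappa$. Let $u$, $T$ and $N$ be the limits of $u^\kappa$, $T^\kappa$ and $\kappa|\nabla T^\kappa|^2$ as $\kappa\to0$. They will have period one in time. For a unit vector $e$, put
\[
\Delta u_\ell=e\cdot[u(x+\ell e)-u(x)],\qquad \Delta T_\ell=T(x+\ell e)-T(x).
\]
Brackets denote the average over $x$, $t$ and $e$.

Let $W_\ell$ be the space-time cube of half-width $\ell$ centered at $(x,t)$. In outer units its duration is the sweeping time. We define $N_\ell=N(W_\ell)/(2\ell)^4$. We define $\ell\epsilon_\ell$ as the mean of $|u(x',t')-u(x'',t')|^3$ over $(x',t'),(x'',t')\in W_{2\ell}$, so that Kolmogorov's relation $\Delta u_\ell\sim(\ell\epsilon_\ell)^{1/3}$ serves to define $\epsilon_\ell$. The refined similarity hypothesis (RSH) for the scalar \cite{rsh} is $\Delta T_\ell\sim\ell^{1/3}\epsilon_\ell^{-1/6}N_\ell^{1/2}$. We write $f\lesssim f'$ if $f\le\ell^{-o(1)}f'$ as $\ell\to0$, and $f\doteq f'$ if this holds in both directions.

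A model is a compact set ${\cal S}$ of triples $(h,g,c)$. Here $h$ and $g$ are the H\"older exponents of the velocity and the scalar, and $c$ is the codimension of the events that carry them. Put
\begin{equation}
Z(p,q)=\min_{\cal S}\,(hp+gq+c).
\label{Z}
\end{equation}
We call the model admissible if $Z(0,0)=0$, $Z(1,2)=1$, and every triple satisfies
\begin{equation}
0<h<1,\qquad 0\le g\le1,\qquad c\ge0,\qquad h+g+c\le4.
\label{adm}
\end{equation}

Our main result is the following. {\em For every admissible model there are incompressible fields $u^\kappa$, Lipschitz in $x$, which converge uniformly to a field $u$ that is H\"older continuous in $x$. On bounded time intervals, the solutions of (\ref{ad}) converge in mean square to a continuous field $T$, and $\kappa|\nabla T^\kappa|^2$ converges to a nonzero measure $N$. For all $p,q\ge0$,
\begin{equation}
\langle|\Delta u_\ell|^p|\Delta T_\ell|^q\rangle\doteq\ell^{Z(p,q)}.
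\label{main1}
\end{equation}
For $q>0$ and all real $p$, and also for $q=0$ and $p\ge0$,
\begin{equation}
\langle\epsilon_\ell^pN_\ell^q\rangle\doteq\ell^{\tau(p,q)},\qquad
\tau(p,q)=Z(3p+q,2q)-p-q .
\label{main2}
\end{equation}}
For $q>0$, points with $N_\ell=0$ contribute zero in (\ref{main2}). With $\zeta_p=Z(p,0)$ and $z_q=Z(0,q)$, the result contains the RSH relation $z_q=q/3+\tau(-q/6,q/2)$ that was assumed in \cite{cc}.

The main hypotheses are also necessary. If (\ref{main1}) and (\ref{main2}) hold in any flow, H\"older's inequality makes $Z$ concave. Boundedness of $T$ makes it nondecreasing in $q$, which is $g\ge0$. Since $\langle N_\ell\rangle$ does not depend on $\ell$, we must have $Z(1,2)=1$, which is the scaling of Yaglom's law. The conditions $0<h<1$, $g\le1$ and $h+g+c\le4$ delimit the range of our construction.

The proof uses nested stirring cells, as in \cite{acm,hr}. In our cells, one dissipative event is decomposed exactly into smaller copies of itself by a spline identity. The scalar stays continuous, and this allows $z_q$ to exceed $1$.

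We begin with a way of finding the velocity from the scalar, using the isosurface coordinates of \cite{nakamura}. Write $x=(x_1,y)$ in $\Omega=(0,1)^3$, with $y=(y_1,y_2)$. Suppose the surface $T=s$ is a graph $x_1=X(s,y,t)$, with $X_s\ge1/2$ and with $X=s$ outside a compact subset of $\Omega$. Then $\nabla T=(1,-\nabla_yX)/X_s$. For any vector field $F=(F_1,F_y)$, the chain rule gives
\begin{equation}
X_s\nabla\cdot F=\partial_s(F_1-F_y\cdot\nabla_yX)+\nabla_y\cdot(X_sF_y).
\label{div}
\end{equation}
Let $F$ be a constant multiple of $e_1$ outside the compact set, and suppose that
\begin{equation}
\partial_t\int X\,dy=\partial_s\int(F_1-F_y\cdot\nabla_yX)\,dy .
\label{layer}
\end{equation}
We claim that a compactly supported incompressible $u$ satisfies $\partial_tT+u\cdot\nabla T=-\nabla\cdot F$.

Indeed, $H=X_t-X_s\nabla\cdot F$ has zero integral over $y$. Hence $H=-\nabla_y\cdot\Phi$, with the compactly supported field
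\[
\Phi_1=-\int_0^{y_1}(H-\phi\bar H)\,dy_1',\qquad
\Phi_2=-\phi(y_1)\int_0^{y_2}\bar H\,dy_2' .
\]
Here $\bar H=\int H\,dy_1$, and $\phi(y_1)$ is a smooth bump of unit integral. Set
\begin{equation}
u_y=\Phi_s/X_s,\qquad u_1=H+u_y\cdot\nabla_yX .
\label{vel}
\end{equation}
By (\ref{div}), $X_s\nabla\cdot u=H_s+\nabla_y\cdot\Phi_s=0$. Also $X_s(\partial_tT+u\cdot\nabla T)=H-X_t$, which proves the claim.

In particular, take $F=0$ and interpolate $X$ linearly in time. Then any two states with the same $\int X\,dy$ are joined by pure advection. We call this a layer flow.

We next define the elementary event. Let $B$ be the eightfold convolution of the indicator function of $[0,1]$. This B-spline \cite{spline} is of class $C^6$, and its integer translates sum to one. Let $\chi(y)\ge0$ be a smooth bump of unit integral, supported in $y_2>1/2$. Put $m(s)=c_0B(16s-4)$, with $c_0>0$ so small that $|m''|\chi\le1/2$. An event of strength $\sigma\in(0,1]$ changes $X=s$, in unit time, into
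\begin{equation}
X=s-\sigma m'(s)\chi(y).
\label{event}
\end{equation}
It lowers $\int T^2/2$ by $\sigma m_0$, where $m_0=\int m\,ds$. The smoothness of $B$ makes all velocities obtained below from (\ref{vel}) at least $C^1$ in $x$.

Split $[0,1]$ into $M\ge2$ equal parts and convolve. This gives the refinement identity
\begin{equation}
m(s)=\sum_{k=0}^{8M-8}b_k\,m\big(M(s-s_k)\big),\qquad s_k=\frac{4M+k-4}{16M}.
\label{ref}
\end{equation}
Here $M^7b_k$ is the number of ways of writing $k$ as an ordered sum of eight integers in $[0,M-1]$. Thus $0<b_k\le1$ and $\sum b_k=M$. Consequently, for each $r\ge0$, the ratio $\sum b_k^r/M$ lies between positive constants that do not depend on $M$. All the intervals $[s_k,s_k+1/M]$ lie in $[1/8,7/8]$.

We now carry out an event by means of smaller ones, called its children. Choose a sequence $(h_i,g_i,c_i)$ dense in ${\cal S}$, with $h_1+2g_1+c_1=1$. For each $J\ge1$, choose a large integer $\lambda=\lambda_J\ge1000\,e^J$, increasing in $J$. For $i\le J$, put
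\begin{equation}
M_i=\max(2,\lfloor\lambda^{g_i}\rfloor),\qquad
R_i=\lceil10^4\lambda^{1-h_i}\rceil,\qquad
S_i=\lceil2\lambda^{4-h_i-g_i-c_i}\rceil .
\label{par}
\end{equation}
We require $2JR_i/\lambda\le1/2$, which is possible because $h_i>0$. By (\ref{adm}) and $Z(1,2)=1$, the numbers $S_i/(\lambda^3M_i)$ are at most $6$, and the first is at least $1$. Therefore
\begin{equation}
\rho=\Big[\sum_{i\le J}\frac{S_i}{\lambda^3M_i}\Big]^{-1}
\quad\hbox{satisfies}\quad \frac1{6J}\le\rho\le1 .
\label{rho}
\end{equation}

Divide the unit time into $J$ equal slots, and slot $i$ into $R_i$ equal rounds. A packet is a group of children, one for each term of (\ref{ref}) with $M=M_i$. Distribute $S_i$ packets as evenly as possible over the rounds of slot $i$. A round then has at most $1+S_i/R_i$ packets, and
\begin{equation}
M_i(1+S_i/R_i)\le\lambda+6\times10^{-4}\lambda^3 .
\label{count}
\end{equation}

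Each round starts from a state (\ref{event}), with $\sigma$ replaced by the part of it already completed. In particular $T=x_1$ for $y_2<1/2$. To child $k$ of a packet we assign a column, the product of $[s_k,s_k+1/M]$ with a square of side $d=(M/\lambda^3)^{1/2}$. Its volume is $\lambda^{-3}$. Columns whose indices agree modulo $17$ have disjoint intervals and can share a square.

We place the squares on a lattice of spacing $2d$ in the zone $1/8<y_1<7/8$, $1/8<y_2<3/8$. To each child we also assign a cube of side $1/\lambda$, on a lattice of spacing $2/\lambda$ in the zone $1/8<x_1,y_1<7/8$, $5/8<y_2<7/8$. By (\ref{count}), as $\lambda\to\infty$ the squares need an area of at most $0.041+o(1)$ out of $3/16$. The cubes need a volume of at most $0.039+o(1)$ out of $9/64$. Both fit when $\lambda_J$ is large.

In the first quarter of the round, the columns are moved one at a time, those with the largest $y_2$ first. A column is translated along $y_2$ into the empty slab $3/8<y_2<5/8$ and is centered there. It is deformed into a cube by diagonal maps of determinant one, and is moved within the slab to face its site. It is then translated along $y_2$ to that site, the farthest sites being filled first.

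Each of these motions is generated by an affine incompressible field, which is the curl of a polynomial. We cut off the polynomial near the swept region. This gives a smooth incompressible flow, supported in $x_1>1/10$, that leaves the other boxes at rest. At the end, $T$ is affine in each cube, depends only on $x_1$, and has range $1/M$.

In the middle half of the round the stirring stops, and each cube performs a rescaled event of strength $\sigma\rho b_k$. In the last quarter the stirring is first reversed. Everything outside the columns returns to its earlier state. In a column whose square has corner $y^0$, the height $X$ has changed by
\[
-\frac{\sigma\rho b_k}{M}\,m'\big(M(s-s_k)\big)\,\chi\big((y-y^0)/d\big).
\]
These changes have disjoint supports, also disjoint from that of $\chi(y)$, so $X_s\ge1/2$ still holds.

By (\ref{ref}) and $d^2=M/\lambda^3$, one packet changes $\int X\,dy$ by exactly $-\sigma\rho\,m'(s)/(\lambda^3M)$. A layer flow therefore brings the state back to the form (\ref{event}), with a larger completed part, and this ends the round. By (\ref{rho}), the completed part after the last round is exactly $\sigma$.

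Throughout the event we also run an eddy $(0,\partial_{y_2}\Psi,-\partial_{y_1}\Psi)$, supported in $0<x_1<1/10$. We take $\Psi=(y_1-\frac12)(y_2-\frac12)$ on a cube of side $1/20$, called the core. Since $T=x_1$ wherever the eddy acts, it does not affect the scalar. It keeps a velocity increment present during the whole event.

This completes the recipe with index $J$. It contains finitely many moves. Hence some $C_J\ge\lambda_J$, increasing in $J$, bounds $|u|$, $|\nabla u|$ and $|\nabla T|$ outside the children, uniformly in $\sigma$.

The cascade starts from $256$ cubes of side $\ell_0=1/16$ in the periodic box. Choose $32$ squares of side $1/16$, at mutual distance at least $1/16$. Cube $k$ is the product of $[k/256,k/256+1/16]$ with the square numbered $k$ modulo $32$. During $0\le t\le1/2$ each cube performs an event of strength one. Since the translates of $B$ sum to one, $\int X\,dy$ is unchanged. A layer flow, now periodic in $s$, restores $T=x_1$ at $t=1$, and the process repeats.

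These events are the cells of level $0$, and the children of level $n$ cells are the cells of level $n+1$. Level $n$ uses the recipe $J(n)$, where $J(n)$ increases to infinity so slowly that
\begin{equation}
\ln C_{J(n)}=o(n).
\label{slow}
\end{equation}
A cell $Q$ of level $n$ is a closed space-time box of side $\ell_n$ and lifetime $t_Q$. It has a scalar range $A_Q$ and a strength $\sigma_Q$. Put
\[
|Q|=\ell_n^3t_Q,\qquad U_Q=\ell_n/t_Q,\qquad N_Q=\sigma_QA_Q^2/t_Q .
\]
For quantities attached to level $n$, the symbols $\lesssim$ and $\doteq$ refer to $\ell_n\to0$ and are uniform over cells. By (\ref{slow}), $C_{J(n)}\doteq1$ and $\ell_{n+1}\doteq\ell_n$.

From a cell to a child, the side, lifetime, range and strength are multiplied by
\begin{equation}
1/\lambda,\qquad 1/(2JR_i),\qquad 1/M_i,\qquad \rho b_k ,
\label{ratios}
\end{equation}
respectively. Thus $U_Q$ and $A_Q$ at least halve, while $U_Q/\ell_n$ and $A_Q/\ell_n$ do not decrease. Also $t_Q\ge\ell_n$. The lattice gaps and the last quarters of the rounds then separate any two cells of level $n$ by at least $\ell_n/2$ in space or in time.

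Let $h_-$ and $h_+$ be the extreme values of $h$ in ${\cal S}$. Then $U_Q\lesssim\ell_n^{h_-}$. The velocities of all the levels therefore sum to a field $u$ that is H\"older continuous in $x$ with any exponent below $h_-$.

Inside $Q$, all later refinements keep the scalar in one interval of length $A_Q$. They therefore converge uniformly to a field $T$. We define $N$ as the measure carried by the intersection of all the levels, with $N(Q)=m_0N_Q|Q|$. These masses add correctly over children by (\ref{rho}) and (\ref{ratios}).

The statistics follow from the sums over the level $n$ cells of one period,
\[
G_n(p,q,r)=\sum_Q|Q|\,U_Q^pA_Q^qN_Q^r ,
\]
with $p$ real and $q,r\ge0$. By (\ref{ratios}),
\[
\frac{G_{n+1}}{G_n}=\sum_{i\le J}\frac{S_i}{2JR_i\lambda^3}
\Big(\frac{2JR_i}{\lambda}\Big)^pM_i^{-q}
\Big(\frac{2JR_i\rho}{M_i^2}\Big)^r\sum_kb_k^r .
\]
Up to constants and fixed powers of $J$, term $i$ equals $\lambda^{\,r-h_i(p+r)-g_i(q+2r)-c_i}$. Since $\ln J/\ln\lambda_J\to0$ and the triples are dense, the ratio is $\lambda^{\,r-Z(p+r,q+2r)+o(1)}$. Multiplying over the levels, we obtain
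\begin{equation}
G_n(p,q,r)\doteq\ell_n^{\,Z(p+r,q+2r)-r}.
\label{G}
\end{equation}

To prove (\ref{main1}), let $n$ be the largest level with $\ell\le\ell_n/1000$, so that $\ell\doteq\ell_n$. A window $W_{2\ell}$ meets at most one cell of each level up to $n$, and these cells are nested. Let $Q$ be the smallest of them, and let $j\le n$ be its level. At each time, the oscillations over the window satisfy
\begin{equation}
{\rm osc}\,u\lesssim U_Q\,\ell/\ell_j,\qquad {\rm osc}\,T\lesssim A_Q\,\ell/\ell_j .
\label{osc}
\end{equation}
Indeed, $Q$ and its ancestors contribute gradients $\lesssim U_Q/\ell_j$ and $\lesssim A_Q/\ell_j$. Descendants are present only if $j=n$. They change $T$ by at most $A_Q$, and $u$ by at most $U_Q\sum_{n'>n}2^{n-n'}C_{J(n')}\lesssim U_Q$. If the window meets no cell, both oscillations are $O(\ell)$.

The centers of the windows that meet $Q$ fill a volume $O(|Q|)$. Moreover $Z(p,q)\le p+q$, because some triple has $c=0$. Hence
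\[
\langle({\rm osc}\,u)^p({\rm osc}\,T)^q\rangle
\lesssim\ell^{p+q}+\sum_{j\le n}(\ell/\ell_j)^{p+q}\,\ell_j^{Z(p,q)}
\lesssim\ell^{Z(p,q)} .
\]

For the lower bound, take $x$ in the inner half of the core of a level $n$ cell. Only the eddy of that cell moves there. If $e$ has components $(e^1,e^2,e^3)$, then
\[
\Delta u_\ell=U_Q(\ell/\ell_n)\,[(e^2)^2-(e^3)^2],\qquad
\Delta T_\ell=A_Q(\ell/\ell_n)\,e^1 .
\]
These points contribute an amount $\doteq G_n(p,q,0)$, which proves (\ref{main1}). The same two bounds prove (\ref{main2}) for $q=0$.

Now let $q>0$. If $N_\ell>0$, then $W_\ell$ meets a level $n$ cell $Q$ and one of its descendants of level $n+2$. Since $\ell_{n+2}<\ell$, the core of this descendant lies in $W_{2\ell}$ for a time at least $\ell_{n+2}$. Its velocity scale is $\doteq U_Q$. Together with (\ref{osc}), this gives
\begin{equation}
\epsilon_\ell\doteq U_Q^3/\ell\qquad\hbox{wherever }N_\ell>0 .
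\label{eps}
\end{equation}

We also need $N_\ell\lesssim N_Q$. The children of a cell that are alive at one time belong to a single round. The sum of their rates $N_{Q'}\ell_{n+1}^3$, divided by the rate $N_Q\ell_n^3$ of the parent, is therefore at most
\[
\frac{2J\rho\,(R_i+S_i)}{\lambda^3M_i}\le4J .
\]
Iterate this down to the first level $n'$ at which all lifetimes are below $\ell$. Lifetimes at that level are $O(\ell_{n'}^{1-h_+})$, so $\ln\ell_{n'}=O(\ln\ell)$. The accumulated product of the factors $4J$ is then $\lesssim1$.

The cells of level $n'$ that meet $W_\ell$ lie in a time interval of length $4\ell$. Thus $N(W_\ell)\lesssim N_Q\ell_n^3\ell$, which is the required bound.

Let $V_Q$ be the set of centers whose $W_\ell$ meets $Q$. These sets are disjoint, and $V_Q$ has volume comparable to $|Q|$. By Fubini's theorem, $\int_{V_Q}N_\ell=m_0N_Q|Q|$. It follows that
\[
\int_{V_Q}N_\ell^q\doteq N_Q^q|Q| .
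\]
For $q\ge1$ the upper bound comes from $N_\ell\lesssim N_Q$, and the lower bound from Jensen's inequality. For $q<1$ the two roles are exchanged. With (\ref{eps}) we obtain $\langle\epsilon_\ell^pN_\ell^q\rangle\doteq\ell^{-p}G_n(3p,0,q)$, and (\ref{G}) gives (\ref{main2}).

It remains to show that molecular diffusion produces these fields. We first let diffusion carry out a single event, at a large P\'eclet number $P=1/D$. Take
\begin{equation}
X=s-\sigma\theta(t)m'(s)\chi(y)+\sigma^{1/2}\omega(t)a(s)\psi(y).
\label{term}
\end{equation}
Here $\omega$ is a smooth bump in $(0,1)$, and $\theta=\int_0^t\omega^2$ with $\theta(1)=1$. The amplitude is $a=a_0\sqrt{m+D}$, where $a_0$ is a smooth cutoff that is supported in $(1/8,7/8)$ and equals one on the support of $m$. The corrugation is
\[
\psi=\eta\,\chi_1(y)\sin[P^2(y_1-\tfrac12)],
\]
where $\chi_1$ is a smooth bump supported in $y_2<1/2$ and even about $y_1=1/2$. Thus $\int\psi\,dy=0$. We fix $\eta$ by $\int|\nabla\psi|^2dy=P$, so that $\eta=O(P^{-3/2})$.

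The derivative $a'$ is bounded uniformly in $P$, because $|m'|\le{\rm const}\sqrt m$ for a nonnegative $C^2$ function of compact support. Hence $X_s=1+O(P^{-3/2})$ on the support of $\psi$, and $X_s\ge1/2$ everywhere once $P$ exceeds a constant $P_0\ge2$. Since $a^2=m+Da_0^2$,
\[
\Gamma(s,t)\equiv D\int\frac{1+|\nabla_yX|^2}{X_s}\,dy=\sigma\omega^2m+O(D).
\]

The residual $\delta=\Gamma-D-\sigma\omega^2m$ is $O(D)$ and vanishes for $s$ outside the support of $a_0$. For the flux $F=-D\nabla T+\delta\chi e_1$, both sides of (\ref{layer}) equal $-\sigma\omega^2m'$. Therefore (\ref{vel}) supplies an incompressible velocity for which
\begin{equation}
\partial_tT+u\cdot\nabla T=D\nabla^2T-\nabla\cdot(\delta\chi e_1),\qquad
D\iint|\nabla T|^2=\sigma m_0+O(D).
\label{term2}
\end{equation}
The second relation holds because its left side equals $\iint\Gamma\,ds\,dt$. All the formulas are explicit, and they bound the $C^1$ norm of $u$ by a fixed power of $P$. We call this a terminal event.

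For a given $\kappa$, a cell of level $n$ has P\'eclet number $P_Q=U_Q\ell_n/\kappa$. Put
\[
K_n=P_0+(n+1)^2C_{J(n)}^2\,G_n(1,2,0)/\ell_n .
\]
By (\ref{G}) and $Z(1,2)=1$, we have $K_n\doteq1$. Starting from level $0$, subdivide a cell of level $n$ if all its children have P\'eclet number at least $K_{n+1}$. Otherwise replace it by a terminal event with $P=P_Q$. The process ends, since $P_Q\le\ell_n/\kappa$. It defines $u^\kappa$ and a comparison field $\tilde T$.

For small $\kappa$, every retained cell has $P_Q\ge K_n$. Terminal cells also have $P_Q\le\lambda_{J(n)}^2K_{n+1}\lesssim1$. Their velocity is therefore $\lesssim U_Q\lesssim\ell_n^{h_-}$. The lowest terminal level tends to infinity as $\kappa\to0$. Consequently $u^\kappa\to u$ and $\tilde T\to T$ uniformly, and $T$ is continuous.

The comparison field satisfies
\[
\partial_t\tilde T+u^\kappa\cdot\nabla\tilde T=\kappa\nabla^2\tilde T-\nabla\cdot E .
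\]
Outside the terminal cells, $E=\kappa\nabla\tilde T$. In a terminal cell, $E$ is $\kappa(A_Q/\ell_n)e_1$ plus the rescaled residual flux of (\ref{term2}). In the part of a retained cell that is not covered by retained children, we thus have $|E|\le{\rm const}\,\kappa\,C_{J(n)}A_Q/\ell_n$. Over one period,
\begin{equation}
\frac1\kappa\iint|E|^2\le{\rm const}\Big[\kappa+\sum_nC_{J(n)}^2
\sum_{Q\ {\rm retained}}\frac{A_Q^2\ell_n^3}{P_Q}\Big].
\label{err}
\end{equation}
The sum of $A_Q^2\ell_n^3$ over level $n$ is $G_n(1,2,0)/\ell_n$. The $n$th term in (\ref{err}) is therefore at most $(n+1)^{-2}$. For fixed $n$ it also vanishes as $\kappa\to0$. By dominated convergence, the right side of (\ref{err}) tends to zero.

The difference $\vartheta=T^\kappa-\tilde T$ is periodic and vanishes initially. It obeys the energy inequality
\[
\frac{d}{dt}\int\vartheta^2+\kappa\int|\nabla\vartheta|^2\le\frac1\kappa\int|E|^2 .
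\]
Hence $T^\kappa\to T$ in mean square, and $\kappa|\nabla T^\kappa|^2$ has the same limit as $\kappa|\nabla\tilde T|^2$.

Outside the terminal cells, the latter has vanishing total mass by (\ref{err}). In a terminal cell its mass is $N(Q)+O(A_Q^2\ell_n^3/P_Q)$ by (\ref{term2}), and these errors also have a vanishing sum. The terminal cells cover the support of $N$, and their diameters tend to zero. The limit is therefore $N$, and the proof is complete.

We now apply the result to log-Poisson statistics. We place the Poisson law on the two increments, where the maximum principle simply forbids scalar multipliers above one. Per unit of $\ln(1/\ell)$, let there be three independent streams of jumps. The first has rate $2-\gamma$ and multiplies the velocity increment by $\beta=(2/3)^{1/3}$. The second has rate $z_\infty-\gamma$ and multiplies the scalar increment by $\beta_T<1$. The third has rate $\gamma$ and does both. With the She--Leveque factor $\ell^{1/9}$ for the velocity,
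\begin{equation}
Z(p,q)=\frac p9+(2-\gamma)(1-\beta^p)+(z_\infty-\gamma)(1-\beta_T^q)
+\gamma(1-\beta^p\beta_T^q).
\label{lp}
\end{equation}
Then $\zeta_p=p/9+2[1-(2/3)^{p/3}]$ is the law of \cite{she}. The condition $Z(1,2)=1$ fixes $\beta_T$, and we arrive at
\begin{equation}
z_q=z_\infty\Big[1-\Big(1-\frac{z_2}{z_\infty}\Big)^{q/2}\Big],\qquad
z_2=\frac{1-\zeta_1}{1-(1-\beta)\gamma/z_\infty}.
\label{zq}
\end{equation}
For $0\le\gamma\le z_\infty$, the exponent $z_2$ ranges from $0.636$ to $0.728$.

This model is admissible for $1\le z_\infty\le3/2$ and every such $\gamma$. The function (\ref{lp}) is concave, and we take ${\cal S}$ to be the closure of the set of its tangent planes at $p,q\ge0$. Since $\ln(1/\beta)<0.14$ and $\ln(1/\beta_T)<0.66$, these planes have $1/9\le h<0.4$, $0\le g<1$ and $c\ge0$.

The number $h+g+c$ is the height of a tangent plane at $(1,1)$. Each Poisson term is a rate times $1-e^{-\xi}$, where $\xi\ge0$ is a linear form in $(p,q)$ whose value $\xi_1$ at $(1,1)$ is below one. The tangent to $1-e^{-\xi}$ has height $1-e^{-\xi}(1+\xi-\xi_1)\le1$ there. Hence $h+g+c\le1/9+2+z_\infty<4$. Equations (\ref{lp}) and (\ref{zq}) are therefore exact, at every order, for a solution of the scalar equation.

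The measured plateau $z_\infty=1.2$ \cite{iyer} may be used as input. For $\gamma=0$, (\ref{zq}) then gives $z_q=0.636$, $0.935$, $1.075$, $1.141$ and $1.187$ at $q=2,4,6,8$ and $12$. Equation (\ref{cc}) with $\gamma_b=0$ gives $0.627$, $0.988$, $1.208$, $1.352$ and $1.526$. The two are close at low order, but (\ref{cc}) has already crossed the plateau at $q=6$.

The same input gives the intermittency exponent $-\tau(0,2)=0.37$ for the scalar dissipation, whereas the value $1/4$ was an input in \cite{cc}. The model also settles the sign of the correlation between $\epsilon_\ell$ and $N_\ell$. From (\ref{main2}), (\ref{lp}) and $Z(3,0)=Z(1,2)=1$,
\[
\tau(1,1)=-\tfrac13\big[(2-\gamma)(1-\beta)+\gamma(1-\beta\beta_T^2)\big]
\le-\tfrac23(1-\beta)\approx-0.084 .
\]
Independence would require $\tau(1,1)=0$. The nearly independent dissipation fields favored in \cite{cc} are thus excluded in this family. A jump that weakens the velocity must also weaken the scalar flux, since otherwise the scalar increment would grow.

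The result has limits. The flows are kinematic, and $\epsilon_\ell$ is defined from velocity increments. The velocity depends on $\kappa$ through its cutoff, as in \cite{bdl}, whereas \cite{anom,hr} treat a single velocity field. The exponents are exact, but the prefactors are controlled only up to $\ell^{o(1)}$.

Finally, the construction does not select $z_\infty$ or $\gamma$. It realizes all the values above with the same velocity exponents, and it realizes the linear law $Z=(p+q)/3$ as well. Within the range (\ref{adm}), incompressible advection, diffusion and refined similarity impose no further relation on the exponents. A derivation of the value $1.2$ must therefore use more information about the Navier--Stokes velocity than its scaling exponents.

\end{document}
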